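\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\def\Cset{{\mathbb C}} \def\Qset{{\mathbb Q}} \def\Zset{{\mathbb Z}}
\def\Ex{{\mathbb E}}
\def\Ascr{{\cal A}} \def\Bscr{{\cal B}} \def\Dscr{{\cal D}}
\def\Rscr{{\cal R}} \def\Sscr{{\cal S}}
\DeclareMathOperator{\rk}{rank} \DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Pf}{Pf} \DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\supp}{supp} \DeclareMathOperator{\ini}{in}

\begin{document}

\begin{flushleft}
{\bf\Large Skew-symmetric flows and matchings to high accuracy in NC}

\medskip Claude. Autonomous unpublished manuscript
\end{flushleft}

\noindent{\bf Abstract.}
We show that the matching number of a general graph with $m$ edges can
be computed to within $\varepsilon m$ deterministically, in time
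$(\log m)^{O(1)}$, by $m^{O(1)}2^{O(\log^3(1/\varepsilon))}$
processors. The same holds for the maximum value of an integer
skew-symmetric flow in a network with $m$ unit capacity arcs. So both
problems are in NC for $\varepsilon=2^{-(\log m)^{1/3}}$. Methods based
on short augmenting paths take time polynomial in $1/\varepsilon$, and
therefore stop at $\varepsilon=(\log m)^{-O(1)}$.

The result follows from a locality principle for the Tutte matrix. To
attain its generic rank to within $O(m/k)$, it suffices to know good
substitutions for graphs on $k$ nodes, even if the input graph cannot
be cut into small pieces. We prove this by finding a barrier in the
kernel of the matrix and linearizing its blossoms, which leaves a
determinant with coefficients of rank one. That determinant is treated
with the help of electrical flows. The algorithm returns the node set of
a large matching, but not its edges.

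\section{Introduction}

A {\em skew-symmetric graph} is a digraph with a fixed-point-free
involution $x\mapsto x'$ on its nodes and on its arcs that takes an arc
$(u,v)$ to an arc $(v',u')$. An {\em IS-flow} is an integer flow from a
source $s$ to $s'$ that is equal on every two arcs $a,a'$. The maximum
IS-flow problem goes back to Tutte~\cite{tut}. It contains both the
maximum flow problem and the problem of finding the matching number
$\nu(G)$ of a general graph $G$. This paper concerns its deterministic
parallel complexity.

Goldberg and Karzanov~\cite{GK} carried the blocking flow method over
to IS-flows with no loss in running time. Their work raises the general
question of whether nonbipartite matching is ever harder than ordinary
flow. For sequential algorithms the gap has nearly closed: there are
now randomized matching algorithms with time bounds
$n^{2+o(1)}$~\cite{LLZ} and $m^{1+o(1)}$~\cite{OAI}. Here and below $n$
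and $m$ are the numbers of nodes and edges, and there are no isolated
nodes, so $n\le 2m$.

For parallel algorithms a gap remains. Matching is in randomized
NC~\cite{lov,MVV}. Fenner, Gurjar and Thierauf~\cite{FGT} derandomized
the bipartite case using quasipolynomially many processors. Chatterjee,
Ghosh, Gurjar, Raj and Thierauf~\cite{CGGRT} recently placed it in NC
(see also~\cite{KS}). Their method replaces variables by matrices, and
this does not preserve the obstruction formed by odd components. For
general graphs, Svensson and Tarnawski~\cite{ST} achieve
polylogarithmic time with $2^{O(\log^3n)}$ processors.

With polynomially many processors one can approximate. For unit
capacities, $O(1/\varepsilon)$ phases of the blocking method bring the
flow value to within $\varepsilon m$ of the optimum. The approximation
schemes of~\cite{FGHP,FMU} also work by removing short augmenting
paths. In all these methods the number of consecutive stages is
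polynomial in $1/\varepsilon$. Our main result removes this dependence
from the running time.

\begin{theorem}\label{tm:main}
There is a deterministic parallel algorithm which, given a graph $G$
and $0<\varepsilon\le1/2$, finds a node set $U$ such that $G[U]$ has a
perfect matching and $|U|/2\ge\nu(G)-\varepsilon m$. It takes
$(\log m)^{O(1)}$ time on $m^{O(1)}2^{O(\log^3(1/\varepsilon))}$
processors.
\end{theorem}

For $\varepsilon=2^{-(\log m)^{1/3}}$ this is an NC algorithm. For
$\varepsilon=1/(2m)$ the answer is exact and the bound is that
of~\cite{ST}. We do use the theorem of~\cite{ST}, but only for graphs
whose size is polynomial in $1/\varepsilon$. Note that such a reduction
to small graphs cannot be made by cutting $G$ into pieces, since $G$
may be an expander.

The theorem falls short of placing general matching in NC. Its error is
measured against $m$, so it says most about sparse graphs. Also, the
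perfect matching of $G[U]$ is certified by a nonzero determinant and is
not constructed.

The algorithm keeps numerical values for the variables of the Tutte
matrix. In each of $O(\log(1/\varepsilon))$ phases it adds to them the
best vector from an explicit set. Greedy improvement of the rank is due
to Geelen~\cite{gee}, who changes one variable at a time and recovers
the Gallai--Edmonds decomposition from a local optimum; see
also~\cite{BJP}. Our phase has to close a constant fraction of the gap.

The crucial point is the following. If no first order perturbation
raises the rank by much, then the kernel of the matrix exhibits a
barrier. Components of the barrier with more than $k$ nodes are few,
and we discard them, as is done for large fragments in~\cite{LLZ}. The
others are blossoms, and each of them contributes one column to a
bipartite matrix. The entries of a column are Pfaffians. However, the
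edges leaving the blossom already move the column in every possible
direction, so all nonlinear terms disappear after a change of
variables. What remains is a {\em read-once determinant}, the
polynomial associated with linear matroid intersection.

For read-once determinants we need points of small multiplicity, chosen
with about $\log^2k$ random bits. The isolating weights of~\cite{GT}
cost too much for this. We show instead that the Newton polytope of
such a determinant, if it projects onto a large cube, is wide in the
direction of a sign vector chosen with $O((\log\log m)^2)$ bits.

The paper is organized as follows. Section~\ref{sec:prel} collects
definitions and known facts. Section~\ref{sec:circ} proves a lemma on
circulations, and Section~\ref{sec:width} derives the width bound from
it. Section~\ref{sec:mult} constructs the points of small multiplicity.
Section~\ref{sec:bar} analyzes the kernel of the Tutte matrix; of
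Sections~\ref{sec:circ}--\ref{sec:mult} it uses only
Theorem~\ref{tm:mult}. The algorithm is given in Section~\ref{sec:alg},
and Section~\ref{sec:app} applies it to IS-flows.

\section{Preliminaries}\label{sec:prel}

We identify the edges of $G=(V,E)$ with $[m]=\{1,\dots,m\}$ and put
$\ell:=\log\log(m+16)$. For a vector $w$ and a set $Z$, $w(Z)$ denotes
$\sum_{e\in Z}w_e$. The set of edges with exactly one end in $F$ is
denoted by $\delta F$. The {\em size} of a set of rational vectors is
its total binary length. A set is {\em explicit of size $N$} if it has
size at most $N$ and can be listed in $(\log mN)^{O(1)}$ time by
$(mN)^{O(1)}$ processors.

The {\em multiplicity} $\mult_b f$ of a nonzero polynomial $f$ at a
point $b$ is the least degree of a term of $f(b+x)$. Equivalently, it
is the least order of a partial derivative of $f$ that is nonzero at
$b$. We use two facts.
\begin{itemize}
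\item[(M1)] If $N(x)$ is a square polynomial matrix with $\det N\ne0$,
then the corank of $N(b)$ is at most $\mult_b\det N$. (After a constant
change of basis, that many columns vanish at $b$.)
\item[(M2)] A nonzero polynomial of degree at most $d$ in two variables
has multiplicity at most $d/R$ at some point of $[R]^2$~\cite{DKSS}.
\end{itemize}

A multiset $\Sigma\subseteq\{\pm1\}^m$ is {\em $(p,\eta)$-biased} if
$|\Ex_{\sigma\in\Sigma}\prod_{e\in Z}\sigma_e|\le\eta$ whenever
$1\le|Z|\le p$. There are explicit such multisets with
$(p\,\eta^{-1}\log m)^{O(1)}$ members, and there is an explicit
$(4,0)$-biased multiset $\Sigma_4$ with $m^{O(1)}$
members~\cite{AGHP,NN}. Adjoining $-\sigma$ to every $\sigma$ preserves
these properties.

\subsection{Tutte Matrices}

The {\em Tutte matrix} $T(x)$ is the skew-symmetric $V\times V$ matrix
with $T_{uv}=-T_{vu}=x_e$ for each edge $e=uv$, $u<v$, and with zeros
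elsewhere. Its principal submatrix on $X$ is $T(x)[X]$. The terms of
$\Pf T(x)[X]$ correspond to the perfect matchings of $G[X]$. The
{\em gap}
$$ g(x):=2\nu(G)-\rk T(x) $$
is always nonnegative. If $U$ indexes a row basis of $T(x)$, then
$T(x)[U]$ is nonsingular. We also need the following; see~\cite{LP}.
\begin{itemize}
\item[(T1)] If $G-A$ has $q$ odd components, then
$q-|A|\le n-2\nu(G)$.
\item[(T2)] (Gallai's lemma.) A connected graph $H$ with
$\nu(H-v)=\nu(H)$ for all nodes $v$ is {\em factor-critical}, i.e.,
each $H-v$ has a perfect matching.
\item[(T3)] For $X=\{v_1<\dots<v_j\}$ with $j$ odd, the vector $c_X(x)$
with entries $(-1)^i\Pf T(x)[X-v_i]$ lies in the kernel of $T(x)[X]$.
\end{itemize}

\begin{theorem}[\cite{ST}]\label{tm:st}
There is an explicit family of $2^{O(\log^3q)}$ nonnegative integer
weight functions on the pairs of a $q$-element set, with values at most
$2^{O(\log^3q)}$, with the following property. Every graph on this set
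that has a perfect matching has a unique minimum weight perfect
matching under one of the functions.
\end{theorem}

\begin{corollary}\label{cor:A}
For $k\ge2$ there is an explicit set $\Ascr\subset\Zset^m$ of size
$m^{O(1)}2^{O(\log^3k)}$ such that, whenever $|X|\le k$ and $G[X]$ has
a perfect matching, $\Pf T(a)[X]\ne0$ for some $a\in\Ascr$.
\end{corollary}
\begin{proof}
Let $V=[n]$, let $q=2k^2$, and take a prime $\pi$ with $n<\pi\le2n$.
One of the maps $v\mapsto(jv\bmod\pi)\bmod q$, $0<j<\pi$, is injective
on $X$~\cite{FKS}. Add to the image of $G[X]$ a perfect matching on the
unused labels and apply Theorem~\ref{tm:st}. Pull the weights back to
$E$, giving weight zero to edges whose ends have the same label. For
one of the resulting functions $w$, the substitution $x_e=t^{w_e}$
turns $\Pf T(x)[X]$ into a nonzero polynomial in $t$ of degree at most
$d=2^{O(\log^3k)}$. Let $\Ascr$ consist of all these substitutions with
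$t\in[d+1]$.
\end{proof}

\subsection{Read-Once Determinants}

Let $\Rscr$ be the class of nonzero polynomials
$$ f=\det(a_1+x_1b_1,\dots,a_m+x_mb_m),\qquad a_e,b_e\in\Cset^m . $$
It is closed under translations of $x$. It contains every nonzero
polynomial $\det(A+\sum_ex_eu_ev_e^{T})$, whatever the order of $A$.
Indeed, this polynomial is the determinant of
$\left(\begin{smallmatrix}A&U\,{\rm diag}(x)\\-V^T&I\end{smallmatrix}\right)$,
where $U$ and $V$ have columns $u_e$ and $v_e$, and we can pass to the
quotient by the span of the first block of columns.

The {\em support} $\supp f$ is the family of sets $Z\subseteq[m]$ such
that $\prod_{e\in Z}x_e$ occurs in $f$. Index $a_e$ by $e^0$ and $b_e$
by $e^1$. Let $I$ be the set of these $2m$ indices, and let $r$ be the
rank function of the matroid that the vectors define on $I$. Then
$Z\in\supp f$ if and only if
$$ B_Z:=\{e^1:e\in Z\}\cup\{e^0:e\notin Z\} $$
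is a base. By Edmonds' matroid intersection theorem~\cite{edm}, the
convex hull of the incidence vectors of these bases is given by
\begin{equation}\label{eq:P}
z(F)\le r(F)\quad(F\subseteq I),\qquad z(e^0)+z(e^1)=1\quad(e\in[m]).
\end{equation}
(These constraints imply $z\ge0$.) For $w\in\Zset^m$, let $\ini_wf$ be
the sum of the terms of $f$ with maximum $w(Z)$. The next lemma is a
special case of a result in~\cite{CGGR}.

\begin{lemma}\label{lm:in}
If $f\in\Rscr$, then $\ini_wf\in\Rscr$. In particular, the homogeneous
part of $f$ of lowest degree is in $\Rscr$.
\end{lemma}
\begin{proof}
Maximize $\sum w_ez(e^1)$ subject to (\ref{eq:P}), and dualize the
equations. This gives numbers $\lambda_e$ such that, for the weights
$\omega(e^0)=\lambda_e$ and $\omega(e^1)=\lambda_e+w_e$, the base $B_Z$
has maximum weight among all bases of the matroid exactly when
$Z\in\supp\ini_wf$. Multiply the vector with index $i$ by
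$t^{\omega(i)}$ and let $t\to\infty$. After normalization, the $m\times
m$ minors on maximum weight bases keep their values and the others tend
to zero. Since the Grassmannian is closed, the limit is again the
vector of minors of a matrix. That matrix represents $\ini_wf$.
\end{proof}

We say that $f$ {\em shatters} $Y\subseteq[m]$ if each subset of $Y$
has the form $Z\cap Y$ with $Z\in\supp f$. Let ${\bf1}$ be the all-unit
vector.

\begin{lemma}\label{lm:shat}
A nonzero multilinear $f$ shatters a set of cardinality
$\mult_{\bf1}f$.
\end{lemma}
\begin{proof}
Let $f_Z$ be the coefficients of $f$, and let $Y$ index a term of least
degree in $f({\bf1}+x)$. Then $\sum_{Z\supseteq Y_1}f_Z$ is nonzero for
$Y_1=Y$ and zero for $Y_1\subsetneq Y$. By inclusion--exclusion,
$\sum_{Z\cap Y=Y_1}f_Z=\pm\sum_{Z\supseteq Y}f_Z\ne0$ for every
$Y_1\subseteq Y$.
\end{proof}

\section{Circulations Correlated with Signs}\label{sec:circ}

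In this section edges have a reference orientation, and flows may take
either sign.

\begin{lemma}\label{lm:circ}
There are a number $\gamma_0=\Omega(\ell^{-1/2})$ and an explicit
multiset $\Sigma=-\Sigma\subseteq\{\pm1\}^m$ with $2^{O(\ell^2)}$
members such that the following holds. Let $1\le\mu\le m$, and let $H$
be a loopless multigraph with at most $64\mu$ edges. Let some edges,
called {\em links}, carry distinct labels from $[m]$. Suppose there is
a set $Y$ of at least $\mu/2$ links, each of which has its ends
connected in $H-Y$. Then there are circulations $\phi^\sigma$ in $H$,
$\sigma\in\Sigma$, with $\|\phi^\sigma\|_\infty\le1$ and
$$ \Ex_\sigma\sum_{{\rm links}\ e}\sigma_e\phi^\sigma_e\ \ge\ \gamma_0\mu . $$
\end{lemma}

\begin{proof}
We project $\sigma$ onto the circulations and then repair the
overloaded edges. This takes five steps.

\smallskip
{\em 1. Passing to expanders.} The volume of a node set is its total
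degree. Put $\psi=1/(512\log(128m))$. While some component has a cut
with fewer edges than $\psi$ times the volume of its smaller side,
delete this cut and charge it to the edge ends on that side. An edge
end is charged at most $\log(128m)$ times, so at most $\mu/4$ edges are
deleted. From now on we work in the remaining graph. Let $P$ be the
orthogonal projection onto its space of circulations.

\smallskip
{\em 2. The diagonal of $P$.} In $H$, any values on $Y$ extend to a
circulation. Each deletion imposes one linear condition. So there is a
set $Y_0\subseteq Y$ of at least $\mu/4$ remaining links on which any
values still extend, and then $\det P[Y_0]>0$. By the transfer current
theorem~\cite{BP}, this determinant is the probability that a uniformly
random maximal forest avoids $Y_0$. Hence it is at least $2^{-64\mu}$.
The inequality of arithmetic and geometric means gives
\begin{equation}\label{eq:tr}
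\tr P[Y_0]\ge|Y_0|\,2^{-64\mu/|Y_0|}\ge c_0\mu,\qquad c_0:=2^{-258}.
\end{equation}

\smallskip
{\em 3. The rows of $P$.} Each row has Euclidean norm at most 1. It
also has $\ell_1$-norm at most some $\beta=O(\log^3(2m))$, $\beta\ge2$,
by the following argument of Kelner and Maymounkov~\cite{KM}. The row
of $I-P$ for an edge $ij$ is the unit electrical flow between $i$ and
$j$. Let $A$ and $\Delta$ be the adjacency and degree matrices of their
component, let $W=(I+A\Delta^{-1})/2$, and let $b=\chi^i-\chi^j$. The
potential of the flow is $\frac12\Delta^{-1}\sum_{t\ge0}W^tb$, so its
$\ell_1$-norm is at most $\frac12\sum_t\|W^tb\|_1$. Each term is at
most 2. By Cheeger's inequality it is also at most
$16\sqrt m\,(1-\psi^2/4)^t$. The sum is thus $O(\psi^{-2}\log(2m))$.

\smallskip
{\em 4. Repair.} We claim that there is $D=O(\log^2(2m))$ such that for
any circulation $\tilde\phi$ there is a circulation $\phi$ with
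\begin{equation}\label{eq:rep}
\|\phi\|_\infty\le1,\qquad
\|\phi-\tilde\phi\|_1\le(D+1)\sum_e\bigl(|\tilde\phi_e|-\tfrac14\bigr)^+ .
\end{equation}
Let $\hat\phi$ be obtained by truncating the values of $\tilde\phi$ to
$[-\frac14,\frac14]$. Choose $\theta$ of least $\ell_1$-norm such that
$\|\theta\|_\infty\le\frac34$ and $\phi:=\hat\phi+\theta$ is a
circulation; the choice $\theta=-\hat\phi$ is feasible. The net value
of $\theta$ across a cut $\delta F$ is at most $|\delta F|/4$ in
absolute value. Therefore, in either direction, at least a third of the
edges of the cut are not saturated by $\theta$. So a ball in the
residual digraph, grown forward or backward, gains a factor $1+\psi/3$
in volume at each step until it has more than half the volume of its
component. It follows that any two nodes of a component are joined by a
residual path of length at most $D=O(\psi^{-1}\log(2m))$.

By minimality, $\theta$ decomposes into paths, with no cycles. None of
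these paths is longer than $D$, or else we could move a small amount of
flow from it to a residual path and decrease $\|\theta\|_1$. The total
value of the paths is at most $\|\tilde\phi-\hat\phi\|_1$, as $\theta$
and $\tilde\phi-\hat\phi$ have the same divergence. This proves
(\ref{eq:rep}).

\smallskip
{\em 5. Choice of $\Sigma$.} Take an even $p=O(\ell)$ with
$$ 64\beta^{1-p}\le c_0/2,\qquad 64(D+1)2^{-p}\le c_0/(32\sqrt p). $$
Let $\Sigma=-\Sigma$ be $(p,\beta^{-p})$-biased, with $2^{O(\ell^2)}$
members. Regard $\sigma$ as a vector on the remaining edges that
vanishes off the links, and put $\tilde\phi=P\sigma/(8\sqrt p)$. By
(\ref{eq:tr}) and Step~3,
$$ \Ex\,\sigma^TP\sigma\ge c_0\mu-64\mu\beta\cdot\beta^{-p}\ge c_0\mu/2 . $$
Expand $\Ex(P\sigma)_e^p$. The terms in which every sign has an even
exponent contribute at most $p^{p/2}$, as they do for independent
signs. The others contribute at most $\beta^{p}\beta^{-p}=1$. Hence
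$$ \Ex\bigl(|\tilde\phi_e|-\tfrac14\bigr)^+\le
   \tfrac14\Ex(4\tilde\phi_e)^p\le2^{-p}. $$
Let $\phi^\sigma$ be given by (\ref{eq:rep}). Then
$$ \Ex\,\sigma^T\phi^\sigma\ge\frac{c_0\mu}{16\sqrt p}-64\mu(D+1)2^{-p}
   \ge\frac{c_0\mu}{32\sqrt p}. $$
\end{proof}

\section{The Width of Newton Polytopes}\label{sec:width}

Keep $\Sigma$ as in Lemma~\ref{lm:circ}, and put $\gamma:=\gamma_0/32$.

\begin{theorem}\label{tm:width}
Let $f\in\Rscr$ be homogeneous of degree $\mu\ge1$, and let $f$ shatter
a set $Y$ with $|Y|\ge\mu/2$. Then
$\Ex_{\sigma\in\Sigma}\max_{Z\in\supp f}\sigma(Z)\ge\gamma\mu$.
\end{theorem}

We can certainly choose $Z\cap Y$ to agree with $\sigma$. The
difficulty is that the rest of $Z$ then depends on $\sigma$ and might
cancel the gain. To control it we build a graph whose circulations are
feasible directions in the polytope (\ref{eq:P}). As in~\cite{LZ},
ranks are estimated through orthogonal projections; this is where
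characteristic zero is used.

\begin{proof}
Let $L\subseteq\Cset^I$ be the row space of the matrix with columns
$a_e,b_e$. By~\cite{GGMS}, each point $z$ of the base polytope is the
diagonal of the orthogonal projection $\Pi$ onto a limit of subspaces
obtained from $L$ by scaling coordinates. Give each pair $ij$ of
distinct elements of $I$ the weight $\Gamma_{ij}=|\Pi_{ij}|^2$. For
$F\subseteq I$, the matrix $\Pi[F]$ has trace $z(F)$, rank at most
$r(F)$, and eigenvalues $\lambda\in[0,1]$. Since $\Pi^2=\Pi$, we have
$\Gamma(\delta F)=\sum\lambda(1-\lambda)$. This sum is at most
$\sum_{\lambda>0}(1-\lambda)$, and each $\lambda$ is within
$2\lambda(1-\lambda)$ of an integer. Therefore
\begin{equation}\label{eq:cut}
\tfrac12\,{\rm dist}(z(F),\Zset)\le\Gamma(\delta F)\le r(F)-z(F).
\end{equation}

Choose independent uniformly random subsets $Y_1,Y_2$ of $Y$, and sets
$Z_1,Z_2\in\supp f$ with $Z_i\cap Y=Y_i$. Apply the above to the
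midpoint $z$ of $B_{Z_1}$ and $B_{Z_2}$. Let $\bar z$ and $\bar\Gamma$
be the expectations of $z$ and $\Gamma$. They do not depend on
$\sigma$. The total weight of $\Gamma$ is
$\sum_ez(e^1)(1-z(e^1))\le\mu$, so the same bound holds for
$\bar\Gamma$.

Say that $F$ {\em splits} $e$ if it contains exactly one of $e^0,e^1$.
Suppose $F$ splits some element of $Y$ and no element outside $Y$. Then
$z(F)\in\frac12+\Zset$ exactly when $F$ splits an odd number of
elements of $Y_1\triangle Y_2$. This has probability $1/2$, so
(\ref{eq:cut}) gives $\bar\Gamma(\delta F)\ge1/8$.

Thus, if we identify $e^0$ with $e^1$ for all $e\notin Y$, then
$8\bar\Gamma$ is feasible for the cut relaxation of the Steiner forest
problem with terminal pairs $\{e^0,e^1\}$, $e\in Y$. For all
nonnegative costs, this relaxation has integrality gap at most
2~\cite{AKR,GW}. By the separation theorem, $16\bar\Gamma$ dominates a
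convex combination of Steiner forests. In other words, there is a
random edge set $J$ on $I$ that joins every terminal pair after the
identifications, and
\begin{equation}\label{eq:J}
\Pr[ij\in J]\le16\,\bar\Gamma_{ij}.
\end{equation}
With probability at least $1/2$ we have $|J|\le32\mu$.

For such a $J$, form $H$ by adding a link from $e^0$ to $e^1$, labelled
$e$, whenever both nodes are incident with $J$. There are at most $|J|$
links, and they include those of $Y$. The ends of each link of $Y$ are
connected in $H-Y$. Take $\phi^\sigma$ from Lemma~\ref{lm:circ}. Define
a vector $d^{J,\sigma}$ on $I$ to be $\phi^\sigma_e$ at $e^1$ and
$-\phi^\sigma_e$ at $e^0$ for each link $e$, and zero elsewhere. If
$|J|>32\mu$, put $d^{J,\sigma}=0$.

The number $d^{J,\sigma}(F)$ is the net flow entering $F$ along links.
This flow leaves $F$ along $J$, so
$d^{J,\sigma}(F)\le|J\cap\delta F|$. By (\ref{eq:cut}) and
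(\ref{eq:J}), the vector
$z^\sigma:=\bar z+\frac1{16}\Ex_Jd^{J,\sigma}$ satisfies (\ref{eq:P}).
Hence $\max_Z\sigma(Z)\ge\sum_e\sigma_ez^\sigma(e^1)$. Now average over
$\sigma$. The contribution of $\bar z$ vanishes since $\Sigma=-\Sigma$,
and the rest is at least $\frac1{16}\cdot\frac12\cdot\gamma_0\mu$.
\end{proof}

\section{Points of Small Multiplicity}\label{sec:mult}

Fix an integer $k\ge2$, and put
$$ \tau:=\lceil8\gamma^{-2}\ln(2k/\gamma)\rceil=O(\ell\log(k\ell)),\qquad
   R:=4k(2\tau+1). $$
Let $\Dscr$ consist of the zero vector and all vectors
$(s\,t^{w_e+\tau})_{e\in[m]}$, where $s,t\in[R]$ and $w$ is a sum of at
most $\tau$ members of $\Sigma$ (possibly of none).

\begin{lemma}\label{lm:step}
If $f\in\Rscr$ and $\mu:=\mult_bf>m/k$, then
$\mult_{b+d}f\le3\mu/4$ for some $d\in\Dscr$.
\end{lemma}
\begin{proof}
Let $h$ be the lowest homogeneous part of $f(b+x)$; it has degree
$\mu$. We first show that $\mult_{\bf1}\ini_wh\le\mu/2$ for one of the
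above sums $w$.

Suppose not, and put $\Phi(w)=\max_{Z\in\supp h}w(Z)$. By
Lemmas~\ref{lm:in} and~\ref{lm:shat}, Theorem~\ref{tm:width} applies to
each $\ini_wh$. It gives $\Ex_\sigma\Phi(w+\sigma)\ge\Phi(w)+\gamma\mu$.
So $\Ex\,\Phi(w)\ge\gamma\tau\mu$ when $w$ is the sum of $\tau$
independent random members of $\Sigma$. On the other hand,
$\Phi(w)\le\gamma\tau\mu/2+\sum_e(w_e-\gamma\tau/2)^+$, and each $w_e$
is a sum of $\tau$ independent uniform signs. Hoeffding's inequality
and $m<k\mu$ yield
$$ \Ex\,\Phi(w)\le\gamma\tau\mu/2+m\tau e^{-\gamma^2\tau/8}<\gamma\tau\mu; $$
a contradiction.

Take such a $w$, and a set $Z$ with $|Z|\le\mu/2$ for which the
derivative $\partial^Z\ini_wh$ is nonzero at ${\bf1}$. Consider
$$ q(s,t):=(\partial^Zf)\bigl(b+(s\,t^{w_e+\tau})_e\bigr). $$
The coefficient of $s^{\mu-|Z|}$ in $q$ is
$(\partial^Zh)((t^{w_e+\tau})_e)$, whose leading coefficient in $t$ is
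$(\partial^Z\ini_wh)({\bf1})$. So $q\ne0$, and $\deg q\le m(2\tau+1)$.
By (M2), $q$ has multiplicity at most $m/(4k)<\mu/4$ at some
$(s,t)\in[R]^2$. Let $d\in\Dscr$ be the corresponding vector.
Substitution of polynomials does not decrease multiplicity, so
$\mult_{b+d}\partial^Zf\le\mu/4$. Hence
$\mult_{b+d}f\le|Z|+\mu/4$.
\end{proof}

\begin{theorem}\label{tm:mult}
There is an explicit set $\Bscr\subset\Zset^m$ of size
$m\,2^{O(\ell^3\log k\,\log(k\ell))}$ such that every $f\in\Rscr$ has
multiplicity at most $m/k$ at some point of $\Bscr$. This size is at
most $m^{O(1)}2^{O(\log^3k)}$.
\end{theorem}
\begin{proof}
Let $\Bscr$ consist of the sums of $\lceil\log_{4/3}k\rceil$ members of
$\Dscr$. Start from $\mult_0f\le m$. Apply Lemma~\ref{lm:step} while
the multiplicity exceeds $m/k$, and add zero vectors afterwards. The
size bound follows from $\log|\Dscr|=O(\tau\ell^2)$. The exponent in it
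is $O(\log^3k)$ if $\log k\ge\ell^3$, and $O(\ell^9)=O(\log m)$
otherwise.
\end{proof}

\section{Barriers in the Kernel of the Tutte Matrix}\label{sec:bar}

Let $\alpha(\zeta)$ be the vector of polynomials of degree less than
$|\Ascr|$ that runs through $\Ascr$ at $\zeta=1,\dots,|\Ascr|$. Define
$\beta(\zeta)$ in the same way for $\Bscr$. Given $p\in\Qset^m$, take
indeterminates $\zeta_1,\dots,\zeta_4$ and put
\begin{equation}\label{eq:x}
\xi:=p+\zeta_1\alpha(\zeta_2),\qquad x:=\xi+\zeta_3\beta(\zeta_4).
\end{equation}
We regard the $\zeta_i$ as algebraically independent complex numbers.

By Corollary~\ref{cor:A}, if $|X|\le k$ and $G[X]$ has a perfect
matching, then the top coefficient of $\Pf T(\xi)[X]$ in $\zeta_1$,
which is $\Pf T(\alpha(\zeta_2))[X]$, is nonzero. Then
$\Pf T(x)[X]\ne0$ as well, as one sees by setting $\zeta_3=0$.
Consequently,
\begin{equation}\label{eq:good}
\rk T(\xi)[X]=\rk T(x)[X]=2\nu(G[X])\qquad\mbox{for all }|X|\le k.
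\end{equation}

Call a subspace $W$ of $\ker T(x)$ {\em flat} if for every edge $uv$
the coordinates $u$ and $v$ are linearly dependent as functions on $W$.
The following is the central statement of the paper.

\begin{theorem}\label{tm:flat}
Every flat subspace $W$ satisfies $\dim W\le n-2\nu(G)+3m/k$.
\end{theorem}

\begin{proof}
{\em The barrier.} Let $D$ be the set of nodes whose coordinate is not
identically zero on $W$, and let $X$ be the node set of a component of
$G[D]$. Since $W$ is flat and $G[X]$ is connected, all coordinates in
$X$ are proportional on $W$. So the restriction of $W$ to $X$ is
spanned by one vector $\kappa_X$, which has no zero entry. The
neighbors of $X$ lie outside $D$, whence $T(x)[X]\kappa_X=0$.

Call $X$ {\em small} if $|X|\le k$, and let $X$ be small. For each
$v\in X$, the row and the column of $v$ in $T(x)[X]$ are combinations
of the other rows and columns. Deleting them preserves the rank, so
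$\nu(G[X-v])=\nu(G[X])$ by (\ref{eq:good}). By (T2), $G[X]$ is
factor-critical. Now (\ref{eq:good}) and (T3) show that $\kappa_X$ is
proportional to $c_X(x)$, and that
\begin{equation}\label{eq:full}
\mbox{no entry of $c_X(\xi)$ is zero.}
\end{equation}

At most $n/k\le2m/k$ components are not small. Therefore the subspace
$W_0$ of vectors of $W$ that vanish on them has
$\dim W_0\ge\dim W-2m/k$.

Let $q$ be the number of small components. For a vector $y$ of edge
variables, let $N(y)$ be the matrix with a row for each $a\in V-D$, a
column for each small component $X$, and entries
$$ N(y)_{aX}=\sum_{v\in X}T(y)_{av}\,c_X(y)_v . $$
A vector of $W_0$ has the form $\sum_X\lambda_Xc_X(x)$, and the rows of
$T(x)$ indexed by $V-D$ say that $N(x)\lambda=0$. Thus
$\dim W_0\le q-\rk N(x)$.

Join $a$ to $X$ if $a$ has a neighbor in $X$, and let $j$ be the
matching number of this bipartite graph. By the deficiency form of
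Hall's theorem, some family of small components exceeds its set $A$ of
neighbors in number by $q-j$. These components are odd components of
$G-A$. So $q-j\le n-2\nu(G)$ by (T1), and it remains to prove
\begin{equation}\label{eq:rank}
\rk N(x)\ge j-m/k .
\end{equation}

\smallskip
{\em Linearizing the blossoms.} We may assume $j>0$. Let $N_0$ be the
$j\times j$ submatrix of $N$ on the rows and columns covered by a
maximum matching of the bipartite graph, and let $F(y)=\det N_0(y)$.
The column $X$ of $N_0(y)$ depends only on the variables of the set
$E_X$ of edges with an end in $X$. These sets are pairwise disjoint,
since no edge joins two components of $G[D]$. The column takes its
values in the coordinate subspace $V_X$ spanned by those rows of $N_0$
that are adjacent to $X$.

Write the column $X$ of $N_0(\xi+u)$ as
$$ C_X+L_X(u)+Q_X(u), $$
where $C_X$ is constant, $L_X$ is linear, and $Q_X$ has only terms of
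degree at least two. For an edge $av$ with $v\in X$ and $a$ a row of
$N_0$, the coefficient of $u_{av}$ in $L_X$ is $\pm c_X(\xi)_v$ times
the unit vector of $a$. By (\ref{eq:full}), $L_X$ maps $\Cset^{E_X}$
{\em onto} $V_X$. This has two consequences.

First, let $F_1(u)$ be the determinant with columns $C_X+L_X(u)$. These
columns range independently over the spaces $V_X$, and the matching
gives a choice of distinct unit vectors, so $F_1\ne0$. Each variable
occurs in at most one column, so its coefficient matrix has rank at
most one. Hence $F_1\in\Rscr$.

Second, let $L_X^+$ be a right inverse of $L_X$. Define a polynomial
map $\varphi$ by adding $L_X^+Q_X(u)$ to the coordinates of $u$ in
$E_X$, for every column $X$. Then $F(\xi+u)=F_1(\varphi(u))$, and
$\varphi(u)-u$ has only terms of degree at least two. So $F(\xi+u)$ and
$F_1(u)$ have the same lowest homogeneous part $h$. By
Lemma~\ref{lm:in}, $h\in\Rscr$.

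By Theorem~\ref{tm:mult}, some derivative $\partial^Zh$ with
$|Z|\le m/k$ is nonzero at a point of $\Bscr$. The coefficients of
$F(\xi+u)$, and thus of $h$, lie in $\Qset(\zeta_1,\zeta_2)$. Therefore
$(\partial^Zh)(\beta(\zeta_4))\ne0$. This is the coefficient of
$\zeta_3^{\deg h-|Z|}$ in $(\partial^ZF)(\xi+\zeta_3\beta(\zeta_4))$.
So $\mult_xF\le m/k$, and (M1) gives (\ref{eq:rank}).
\end{proof}

\noindent{\bf Remark.} The barrier depends on $x$, and there are
exponentially many possible barriers. This does no harm, because one
generic point of the curve $\beta$ serves all of them at once.

\section{The Algorithm}\label{sec:alg}

We need to extract a constant fraction of the rank of a linear matrix.
The following argument combines Gurvits' operator scaling~\cite{gur}
with a trace bound for the rank, a combination also used
in~\cite{DGOS}.

\begin{lemma}\label{lm:third}
If a complex matrix $M(y)=\sum_ey_eM_e$ has generic rank $\rho$, then
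$\rk M(\sigma)\ge\rho/3$ for some $\sigma\in\Sigma_4$.
\end{lemma}
\begin{proof}
Passing to a submatrix, assume that $M$ has order $\rho>0$ and
$\det M(y)\ne0$. Among the limits of tuples $(PM_eQ)_e$ with
$\det P=\det Q=1$, choose one, $(N_e)$, that minimizes the sum of
squared Frobenius norms. It is nonzero, since it has the same
determinant polynomial. By first order optimality, $\sum N_eN_e^*$ and
$\sum N_e^*N_e$ are scalar matrices, and after rescaling both equal
$I$. For $N=\sum\sigma_eN_e$ we have $\rk N\le\rk M(\sigma)$.

Average over $\Sigma_4$. Then $\Ex\tr NN^*=\rho$ and
$$ \Ex\tr(NN^*)^2\le\tr\Bigl(\sum_eN_eN_e^*\Bigr)^2
   +\tr\Bigl(\sum_eN_e^*N_e\Bigr)^2
   +\sum_{e,f}\bigl|\tr(N_eN_f^*)^2\bigr|\le3\rho, $$
because the last sum is at most $\sum_{e,f}\|N_eN_f^*\|^2=\rho$. The
function $2\lambda/3-\lambda^2/9$ vanishes at zero and is at most 1.
Summing it over the eigenvalues of $NN^*$ gives
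$\Ex\rk N\ge2\rho/3-\rho/3$.
\end{proof}

Put $d:=n(|\Ascr|+|\Bscr|)$ and define
$$ \Sscr:=\{z_1\alpha(z_2)+z_3\beta(z_4)+z_5\sigma:\
   z_1,\dots,z_5\in\{0,\dots,d\},\ \sigma\in\Sigma_4\}. $$
This set is explicit of size $m^{O(1)}2^{O(\log^3k)}$.

\begin{lemma}\label{lm:phase}
For each $p\in\Qset^m$ there is $s\in\Sscr$ with
$$ g(p+s)-3m/k\ \le\ \tfrac23\bigl(g(p)-3m/k\bigr). $$
\end{lemma}
\begin{proof}
Take $x$ as in (\ref{eq:x}). Since $x$ specializes to $p$, we have
$g(x)\le g(p)$. Let the columns of a matrix $K$ form a basis of
$\ker T(x)$; their number is $n-2\nu(G)+g(x)$. Let $\rho$ be the
generic rank of $M(y):=K^TT(y)K$.

Choose an inclusion-wise maximal matching $J$ such that the $2|J|$ rows
of $K$ at its nodes are linearly independent. The matrix $M$ has rank
$2|J|$ at the incidence vector of $J$, so $2|J|\le\rho$. By maximality,
the vectors of $\ker T(x)$ that vanish at the nodes of $J$ form a flat
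subspace. Its codimension in the kernel is $2|J|$. So
Theorem~\ref{tm:flat} gives $\rho\ge g(x)-3m/k$.

Take $\sigma$ from Lemma~\ref{lm:third} and a new indeterminate
$\zeta_5$. By a congruence, bring $T(x)$ to the form of a nonsingular
block plus a zero block. The Schur complement of the first block in
$T(x)+\zeta_5T(\sigma)$ is $\zeta_5M(\sigma)+O(\zeta_5^2)$. Hence
$g(x+\zeta_5\sigma)\le g(x)-\rho/3$, and $x+\zeta_5\sigma$ satisfies
the required inequality. A largest nonzero minor of
$T(x+\zeta_5\sigma)$ is a polynomial of degree at most $d$ in
$\zeta_1,\dots,\zeta_5$. It stays nonzero at some point of
$\{0,\dots,d\}^5$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tm:main}]
We may assume $\varepsilon\ge1/(2m)$. Put $k=\lceil2/\varepsilon\rceil$
and construct $\Sscr$. The algorithm starts with $p=0$ and performs
$\lceil\log_{3/2}(2k)\rceil$ phases, each consisting of two steps:
\begin{itemize}
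\item[(P1)] Compute $\rk T(p+s)$ for all $s\in\Sscr$ in parallel.
\item[(P2)] Update $p:=p+s$, where $s$ gives the largest rank.
\end{itemize}
Initially $g(p)\le2m$. By Lemma~\ref{lm:phase}, at the end
$g(p)\le4m/k\le2\varepsilon m$. Output the set $U$ of nodes whose rows
in $T(p)$ are not spanned by the preceding rows. Then $T(p)[U]$ is
nonsingular, so $G[U]$ has a perfect matching, and
$|U|=2\nu(G)-g(p)$.

The vector $p$ is always a sum of $O(\log k)$ members of $\Sscr$, so
all matrices have size $m^{O(1)}2^{O(\log^3k)}$. The rank of a rational
matrix is computable in NC~\cite{mul}, and $k=O(m)$. The bounds on time
and processors follow.
\end{proof}

\section{Applications to Skew-Symmetric Flows}\label{sec:app}

A graph of maximum degree $\Delta$ has $m\le2\Delta\nu(G)$. So the
additive error can be turned into a relative one.

\begin{corollary}
If $\Delta$ and $1/\varepsilon$ are at most $2^{O((\log n)^{1/3})}$,
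then a node set $U$ such that $G[U]$ has a perfect matching and
$|U|/2\ge(1-\varepsilon)\nu(G)$ can be found in NC.
\end{corollary}

For IS-flows no bound on the degrees is needed.

\begin{theorem}
In a skew-symmetric network with $m$ arcs of unit capacity, the maximum
IS-flow value can be computed to within $\varepsilon m$
deterministically, in $(\log m)^{O(1)}$ time, by
$m^{O(1)}2^{O(\log^3(1/\varepsilon))}$ processors.
\end{theorem}
\begin{proof}
We may delete loops, arcs entering $s$, and arcs leaving
$s'$~\cite{GK}. Consider a pair $v,v'$ of nodes other than $s,s'$, with
$j$ arcs incident with $v$. Replace $v$ by a Bene\v{s}
network~\cite{ben}, and $v'$ by its reversed copy. This network has
$O(j\log(2j))$ nodes of bounded degree, and it links any set of
incoming arcs to any equally large set of outgoing arcs by arc-disjoint
paths. So the maximum IS-flow value $f^*$ is unchanged. Let $E_1$ be
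the new arc set.

Form an undirected graph $G$ with a node for each $a\in E_1$. Join $a$
to $a'$. Join $a$ to $b'$ whenever the head of $a$ is the tail of $b$.
Attach a new pendant node to each $a$ that enters $s'$. Then $G$ has
$O(m\log m)$ edges.

Take a matching that covers $E_1$, and send one unit along $a$ and $a'$
whenever $aa'$ is not in the matching. At every node other than $s,s'$,
the matching pairs the used incoming arcs with the used outgoing arcs.
So we obtain an IS-flow, and its value is the number of covered pendant
nodes. Conversely, every IS-flow arises in this way. The edges $aa'$
cover $E_1$, so some maximum matching covers $E_1$ too. Therefore
$2\nu(G)=|E_1|+f^*$.

Apply Theorem~\ref{tm:main} with accuracy
$\Theta(\varepsilon/\log m)$. The factor $\log m$ costs only
$2^{O(\ell^3)}=m^{O(1)}$ in the number of processors.
\end{proof}

By the reduction in~\cite{GK}, the same bounds hold for the maximum
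number of edges in a subgraph with prescribed upper bounds on the
degrees.

\medskip
\noindent{\bf Remark.} The exponent 3 comes from Theorem~\ref{tm:st}.
For any set $\Ascr$ with the property in Corollary~\ref{cor:A}, the
number of processors is polynomial in $m$, in the size of $\Ascr$, and
in $2^{\ell^3\log k\log(k\ell)}$. What prevents an exact NC algorithm
along these lines is both this last factor and the large components
discarded in Theorem~\ref{tm:flat}.

\small
\begin{thebibliography}{99}

\bibitem{AKR} A.~Agrawal, P.~Klein and R.~Ravi. When trees collide: an
approximation algorithm for the generalized Steiner problem on
networks. {\sl SIAM J. Comput.} {\bf24} (1995) 440--456.

\bibitem{AGHP} N.~Alon, O.~Goldreich, J.~H{\aa}stad and R.~Peralta.
Simple constructions of almost $k$-wise independent random variables.
{\sl Random Structures Algorithms} {\bf3} (1992) 289--304.

\bibitem{ben} V.~E. Bene\v{s}. {\sl Mathematical Theory of Connecting
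Networks and Telephone Traffic}. Academic Press, 1965.

\bibitem{BJP} M.~Bl\"aser, G.~Jindal and A.~Pandey. A deterministic
PTAS for the commutative rank of matrix spaces. {\sl Theory of
Computing} {\bf14} (2018).

\bibitem{BP} R.~Burton and R.~Pemantle. Local characteristics, entropy
and limit theorems for spanning trees and domino tilings via
transfer-impedances. {\sl Ann. Probab.} {\bf21} (1993) 1329--1371.

\bibitem{CGGR} A.~Chatterjee, S.~Ghosh, R.~Gurjar and R.~Raj. Border
complexity of symbolic determinant under rank one restriction. In
{\sl Proc. CCC}, 2023.

\bibitem{CGGRT} A.~Chatterjee, S.~Ghosh, R.~Gurjar, R.~Raj and
T.~Thierauf. Bipartite matching is in NC. Preprint, 2026.

\bibitem{DGOS} Z.~Dvir, A.~Garg, R.~Oliveira and J.~Solymosi. Rank
bounds for design matrices with block entries and geometric
applications. {\sl Discrete Analysis}, 2018.

\bibitem{DKSS} Z.~Dvir, S.~Kopparty, S.~Saraf and M.~Sudan. Extensions
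to the method of multiplicities, with applications to Kakeya sets and
mergers. {\sl SIAM J. Comput.} {\bf42} (2013) 2305--2328.

\bibitem{edm} J.~Edmonds. Submodular functions, matroids, and certain
polyhedra. In {\sl Combinatorial Structures and Their Applications},
Gordon and Breach, 1970, pp.~69--87.

\bibitem{FGT} S.~Fenner, R.~Gurjar and T.~Thierauf. Bipartite perfect
matching is in quasi-NC. In {\sl Proc. STOC}, 2016.

\bibitem{FMU} M.~Fischer, S.~Mitrovi\'c and J.~Uitto. Deterministic
$(1+\varepsilon)$-approximate maximum matching with
poly$(1/\varepsilon)$ passes in the semi-streaming model and beyond.
In {\sl Proc. STOC}, 2022.

\bibitem{FGHP} T.~Fischer, A.~V. Goldberg, D.~J. Haglin and S.~Plotkin.
Approximating matchings in parallel. {\sl Inform. Process. Lett.}
{\bf46} (1993) 115--118.

\bibitem{FKS} M.~L. Fredman, J.~Koml\'os and E.~Szemer\'edi. Storing a
sparse table with $O(1)$ worst case access time. {\sl J. ACM} {\bf31}
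(1984) 538--544.

\bibitem{gee} J.~F. Geelen. An algebraic matching algorithm.
{\sl Combinatorica} {\bf20} (2000) 61--70.

\bibitem{GGMS} I.~M. Gelfand, R.~M. Goresky, R.~D. MacPherson and
V.~V. Serganova. Combinatorial geometries, convex polyhedra, and
Schubert cells. {\sl Adv. Math.} {\bf63} (1987) 301--316.

\bibitem{GW} M.~X. Goemans and D.~P. Williamson. A general
approximation technique for constrained forest problems. {\sl SIAM J.
Comput.} {\bf24} (1995) 296--317.

\bibitem{GK} A.~V. Goldberg and A.~V. Karzanov. Maximum skew-symmetric
flows and matchings. {\sl Math. Program.} {\bf100} (2004) 537--568.

\bibitem{GT} R.~Gurjar and T.~Thierauf. Linear matroid intersection is
in quasi-NC. In {\sl Proc. STOC}, 2017.

\bibitem{gur} L.~Gurvits. Classical complexity and quantum
entanglement. {\sl J. Comput. System Sci.} {\bf69} (2004) 448--484.

\bibitem{KM} J.~Kelner and P.~Maymounkov. Electric routing and
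concurrent flow cutting. {\sl Theoret. Comput. Sci.} {\bf412} (2011)
4123--4135.

\bibitem{KS} S.~Kopparty and S.~Saraf. On the CGGRT criterion for
detecting bipartite perfect matchings in NC. arXiv:2607.15554, 2026.

\bibitem{LLZ} G.~Z. Li, J.~Li and J.~Zhang. Maximum cardinality
matching in $n^{2+o(1)}$ time. arXiv:2610.40591, 2026.

\bibitem{lov} L.~Lov\'asz. On determinants, matchings, and random
algorithms. In {\sl Proc. FCT}, 1979, pp.~565--574.

\bibitem{LP} L.~Lov\'asz and M.~D. Plummer. {\sl Matching Theory}.
Akad\'emiai Kiad\'o, Budapest, 1986.

\bibitem{LZ} A.~Lubotzky and E.~Zelmanov. Dimension expanders.
{\sl J. Algebra} {\bf319} (2008) 730--738.

\bibitem{mul} K.~Mulmuley. A fast parallel algorithm to compute the
rank of a matrix over an arbitrary field. {\sl Combinatorica} {\bf7}
(1987) 101--104.

\bibitem{MVV} K.~Mulmuley, U.~V. Vazirani and V.~V. Vazirani. Matching
is as easy as matrix inversion. {\sl Combinatorica} {\bf7} (1987)
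105--113.

\bibitem{NN} J.~Naor and M.~Naor. Small-bias probability spaces:
efficient constructions and applications. {\sl SIAM J. Comput.}
{\bf22} (1993) 838--856.

\bibitem{OAI} OpenAI. Almost-linear-time maximum-cardinality matching
in general graphs. Preprint, github.com/openai/math, 2026.

\bibitem{ST} O.~Svensson and J.~Tarnawski. The matching problem in
general graphs is in quasi-NC. In {\sl Proc. FOCS}, 2017;
arXiv:1704.01929.

\bibitem{tut} W.~T. Tutte. Antisymmetrical digraphs. {\sl Canad. J.
Math.} {\bf19} (1967) 1101--1117.

\end{thebibliography}
\end{document}
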